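\documentclass[a4paper,10pt]{article}
\usepackage{amsthm,amsmath,amssymb,enumerate,algorithm,algpseudocode}
\usepackage[margin=28mm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\OPT{\mathrm{OPT}}
\def\eps{\varepsilon}

\begin{document}

\begin{center}
{\bfseries\LARGE A $(9/5+\eps)$-approximation for\\[2mm] weighted job interval selection}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\bfseries Abstract:}
In the \emph{weighted job interval selection problem}, a set of weighted intervals is partitioned into jobs, and we look for a heaviest subset in which i) no two intervals intersect, ii) no two intervals belong to the same job. The problem generalizes weighted $d$-distance matching, and it is the discrete form of non-preemptive throughput maximization. A ratio of $e/(e-1)+\eps$ has been known for unit weights since 2001, but the best published ratio for arbitrary weights has remained $2$.

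$\quad$We give a randomized polynomial-time $(9/5+\eps)$-approximation algorithm for every fixed $\eps>0$. Each interval may have its own weight. The algorithm rounds a linear program of polynomial size, whose integrality gap obeys the same bound. The guarantee extends to circular arcs, and to weighted throughput maximization on unrelated machines with time windows given in binary.
\end{quote}

\section{Introduction}

An instance of the \emph{weighted job interval selection problem} consists of a set $E$ of $n$ non-empty bounded intervals of the form $[a,b)$, a partition of $E$ into \emph{jobs}, and a weight $w_I>0$ for each $I\in E$. A set $M\subseteq E$ is \emph{feasible} if its intervals are pairwise disjoint and belong to distinct jobs. We want a feasible set of maximum weight, and we denote this weight by $\OPT$.

For an application, consider a telescope and a list of requested observations. Each observation is possible during certain periods, and both its length and its value depend on the period chosen. The telescope follows one target at a time, and repeating an observation is worthless. Several machines can be modeled by placing their time axes on disjoint parts of the line.

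The $d$-distance matching problem of Madarasi~\cite{M1} is a special case. Given the bipartite graph with ordered class $S=\{s_1,s_2,\dots\}$ and other class $T$, regard each $t\in T$ as a machine, and give job $s_i$ the interval $[i,i+d)$ on each machine adjacent to $s_i$. The guarantees of~\cite{M1} for the weighted case tend to $2$ as $d$ grows. We show that one can stay well below $2$ even if a job is offered at many positions of the same machine, each with its own distance and weight.

\paragraph{Previous work}
For weighted $d$-distance matchings, Madarasi~\cite{M1} gave a $(2-\frac1d)$-approximation. He later proved APX-hardness and bounded the integrality gap of the natural relaxation by $2-\frac2d$~\cite{M2}. If each job has at most one interval per machine, then the algorithm of Fleischer, Goemans, Mirrokni and Sviridenko for separable assignment problems~\cite{FGMS} applies and has ratio $e/(e-1)$. This covers plain distance matchings, so our result concerns the general problem, where a single machine is already hard.

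Spieksma~\cite{S} showed that job interval selection is APX-hard, that the greedy algorithm is a $2$-approximation for unit weights, and that the natural relaxation has integrality gap $2$. For arbitrary weights, ratio $2$ is attained by LP rounding~\cite{BGNS} and by combinatorial algorithms~\cite{BBFNS,BD}. Chuzhoy, Ostrovsky and Rabani~\cite{COR} obtained $e/(e-1)+\eps$ for unit weights, and Beniaminy, Nutov and Ovadia~\cite{BNO} extended this to bounded weights.

In throughput maximization, a job may run anywhere inside a time window. The unweighted problem has seen a series of improvements~\cite{ILM,AGTW,TX}, leading to $12/11+\eps$~\cite{CKKMOS}. For arbitrary weights, the best published polynomial-time ratio we know of is still the $2+\eps$ of~\cite{BBFNS,BD}, even on one machine; see the overview in~\cite{AGTW}.

\paragraph{Our results}
The main result is the following.

\begin{thm}\label{thm:main}
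For every fixed $\eps>0$, there is a randomized polynomial-time algorithm for the weighted job interval selection problem that returns a feasible set of expected weight at least $(5/9-\eps)\OPT$.
\end{thm}

The bound holds against the optimum of an explicit linear program. Theorem~\ref{thm:windows} gives the same ratio for weighted throughput maximization on unrelated machines.

The method of~\cite{COR} cuts the line into blocks that hold few intervals of a solution, and samples a schedule for each block. With arbitrary weights, one heavy interval may compete with any number of light ones, so we use a hierarchy of blocks instead. We build it in Section~\ref{sec:lp} by measuring length with the weight of the fractional solution.

Section~\ref{sec:round} rounds the hierarchy from heavy to light. Each job makes a \emph{first choice} that ignores the heavier jobs. If this fails, it may make a \emph{second choice} among the places they left free. The difficulty is that the places of a job may tend to be occupied simultaneously. We bound this correlation for two places, using the first choices alone. Applying the bound to the leftmost and the rightmost candidate of a job then verifies Hall's condition for the second choices.

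Several ingredients are borrowed. Sampling a schedule per block comes from~\cite{COR}, and shifted nested grids are used as in~\cite{EJS}. The first choices are a variant of the fair contention resolution of Feige and Vondr\'ak~\cite{FV}. Turning a fractional solution into color classes follows~\cite{BGNS,M1}.

\paragraph{Notation}
For $x\in\R^E$ and $X\subseteq E$, let $x(X)=\sum_{I\in X}x_I$. We write $a^+=\max\{a,0\}$. A \emph{window} is any non-empty, possibly unbounded, interval of $\R$. The algorithms are described with exact samples from uniform and Poisson distributions. Polynomially many random bits reproduce the resulting decisions up to an exponentially small error, which we ignore.

\section{Linear programming}\label{sec:lp}

This section strengthens the natural relaxation, and reduces Theorem~\ref{thm:main} to a rounding problem on a tree.

\subsection{The relaxation}

For a window $W$ and a number $\omega\geq0$, let
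\[
 K_W=\{J\in E: J\supseteq W\},\qquad U_{W,\omega}=\{I\in E: I\subsetneq W,\ w_I>\omega\}.
\]
Fix a positive integer $k$. The program $\mathrm{LP}_k$ has a variable $x_I\geq0$ for each $I\in E$, and a variable $\lambda^{W,\omega}_C\geq0$ for each feasible $C\subseteq U_{W,\omega}$ with $1\leq|C|\leq k$. It maximizes $\sum_I w_Ix_I$ subject to
\begin{align}
 x(\{I: t\in I\})&\leq1 &&\text{for all } t\in\R,\label{eq:load}\\
 x(\{I\in j: I\subsetneq W\})+x(K_W)&\leq 1 &&\text{for all jobs $j$ and all $W$},\label{eq:clique}\\
 \textstyle\sum_{C\ni I}\lambda^{W,\omega}_C&=x_I &&\text{for all $W,\omega$ and $I\in U_{W,\omega}$},\label{eq:marg}\\
 \textstyle\sum_{C}\lambda^{W,\omega}_C&\leq 1-x(K_W)+x(U_{W,\omega})/k &&\text{for all } W,\omega.\label{eq:conf}
\end{align}
Only $O(n^2)$ windows and $O(n)$ values of $\omega$ give distinct constraints, so the size of $\mathrm{LP}_k$ is $n^{O(k)}$.

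The characteristic vector of a feasible set $M$ extends to a solution. Indeed, the intervals in (\ref{eq:load}) conflict pairwise, and so do those in (\ref{eq:clique}). If $M$ meets $K_W$, then it avoids $U_{W,\omega}$, and we take $\lambda^{W,\omega}=0$. Otherwise, we split $M\cap U_{W,\omega}$ into $\lceil |M\cap U_{W,\omega}|/k\rceil$ sets of size at most $k$, and give each of them value $1$. Hence the optimum of $\mathrm{LP}_k$ is at least $\OPT$.

\subsection{Reduction to layered instances}

\begin{defn}\label{def:layered}
A \textbf{layered instance} consists of intervals partitioned into jobs, a number $x_I>0$ for each interval, and a rooted tree whose nodes are called \textbf{blocks}. The depth of a block is its \textbf{level}, and the blocks of each level are linearly ordered. Each interval belongs to one block other than the root, and the intervals of a job belong to blocks of the same level. Each interval \textbf{covers} a set of children of its block, together with all their descendants. We require that
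\[
 y_B:=1-x(\{J: J\text{ covers }B\})
\]
is positive for every block $B$, and that the following hold.
\begin{enumerate}[(L1)]
\item For each block $B$, we are given the distribution of a random set $R_B$ of its intervals, called its \textbf{proposal}, with $\P(I\in R_B)=x_I/y_B$. No two intervals of $R_B$ belong to the same job or cover the same block.
\item Let $j$ be a job and let $B\leq B'$ be blocks of its level. If the intervals of $j$ in the blocks from $B$ to $B'$, inclusive, have total $x$-value $\sigma$, then the intervals covering both $B$ and $B'$ have total $x$-value at most $1-\sigma$.
\end{enumerate}
A set of intervals is \textbf{admissible} if its members belong to distinct jobs and none of them covers the block of another.
\end{defn}

The next theorem is proved in Section~\ref{sec:round}.

\begin{thm}\label{thm:round}
Given a layered instance and $0<\delta<1$, one can generate independent proposals $R_B$ and an admissible set $M\subseteq\bigcup_BR_B$ such that $\P(I\in M)\geq\frac59x_I-8\delta$ for every interval $I$. The running time is polynomial in $1/\delta$ and the size of the instance.
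\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume that $\eps=1/m$ for an integer $m\geq5$, and let $\Lambda=m^5$ and $k=\Lambda^m$. Scale the weights so that the largest is $1$. Let $x$ be an optimal solution to $\mathrm{LP}_k$, and let $Z\geq\OPT\geq1$ be its value. We ignore the intervals with $x_I=0$. Discarding an interval $I$ \emph{costs} $w_Ix_I$.

\emph{Levels.} Let $u_\ell=\Lambda^{a-m(\ell-1)}$ for $\ell\geq1$, where $a\in\{0,\dots,m-1\}$. The sets $\bigcup_\ell(u_{\ell+1},\Lambda u_{\ell+1}]$ are disjoint for distinct values of $a$. Hence we can choose $a$ so that discarding the intervals with weight in this set costs at most $\eps Z$. We also discard the intervals of weight below $\eps/n$, which costs at most $\eps\leq\eps Z$. Each remaining interval has its weight in $(\Lambda u_{\ell+1},u_\ell]$ for a unique $\ell$, which is its level. There are $O(\log n)$ levels. We split every job into new jobs, one for each level.

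\emph{Blocks.} Let $\nu$ be the measure on $\R$ obtained by spreading mass $w_Ix_I$ uniformly over $I$ for each $I\in E$. The function $\varphi(t)=\nu((-\infty,t])$ is continuous and non-decreasing. By (\ref{eq:load}),
\[
 \sum_I x_I\nu(I)\leq\nu(\R)=Z,
\]
so we can discard the intervals with $\nu(I)>mw_I$ at a cost of at most $\eps Z$.

Let $\Delta_\ell=m^2u_\ell$, and draw $\xi$ uniformly from $[0,\Delta_1)$. The blocks of level $\ell\geq1$ are the non-empty sets
\[
 \varphi^{-1}\big([\xi+i\Delta_\ell,\ \xi+(i+1)\Delta_\ell)\big),\qquad i\in\mathbb Z,
\]
ordered from left to right, and the root is $\R$. They form a tree because $\Delta_\ell/\Delta_{\ell+1}$ is an integer. A block of level $\ell$ has measure at most $\Delta_\ell$, with equality if it is bounded. A remaining interval of level $\ell$ has measure at most $\eps\Delta_\ell$, so with probability at least $1-\eps$ it is a proper subset of a block of its level. In this case it belongs to that block, and otherwise we discard it. The expected cost of all discarded intervals is at most $4\eps Z$. We keep only the blocks that have intervals, and their ancestors.

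An interval $J$ of level $\ell$ covers the blocks of level $\ell+1$ contained in $J$, and their descendants. Note that $J$ contains every block it covers. We claim that $x'=(1-\eps)x$ defines a layered instance. By (\ref{eq:load}),
\[
 y_B\geq1-(1-\eps)x(K_B)\geq\eps .
\]
Condition (L2) follows from (\ref{eq:clique}) for the convex hull of $B\cup B'$. For (L1), let $B$ be a block of level $\ell$ and let $\omega=\Lambda u_{\ell+1}$. Then $x(U_{B,\omega})\leq\nu(B)/\omega\leq m^2\Lambda^{m-1}\leq\eps k$, so (\ref{eq:conf}) gives
\[
 (1-\eps)\sum_C\lambda^{B,\omega}_C\leq(1-\eps)\big(1+\eps-x(K_B)\big)\leq y_B .
\]
Choose $C$ with probability $(1-\eps)\lambda_C^{B,\omega}/y_B$, and the empty set with the remaining probability. Let $R_B$ consist of the members of $C$ that belong to $B$. Now (L1) follows from (\ref{eq:marg}) and the feasibility of $C$.

\emph{Repair.} Apply Theorem~\ref{thm:round} with $\delta=\eps/(8n)$. The resulting set $M$ has expected weight at least $\frac59(1-5\eps)Z-\eps Z$. Its intervals of the same level are disjoint, since they lie in distinct blocks or in the same proposal.

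Say that an interval $J$ of level $\ell$ \emph{grazes} an interval $I$ of a larger level if $I$ is contained in a block of level $\ell+1$ that meets $J$ but is not contained in $J$. Since $M$ is admissible, two of its intervals can intersect only if one grazes the other. We delete every interval of $M$ that is grazed by another one. For a fixed $J$, there are at most two such blocks, hence
\[
 \sum_{I:\,J\text{ grazes }I}w_Ix_I\leq2\Delta_{\ell+1}\leq2\eps^3w_J .
\]
Two intervals $I,J$ of distinct levels are both proposed with probability at most $x_Ix_J/\eps^2$. Thus the expected deleted weight is at most $2\eps Z$.

Finally, an original job may have one interval on each level. Their weights drop by a factor of at least $\Lambda$ from one to the next, so keeping only the heaviest loses at most an $\eps$ fraction. The set is now feasible, and its expected weight is at least
\[
 (1-\eps)\big(\tfrac59(1-5\eps)-3\eps\big)Z\geq\big(\tfrac59-7\eps\big)Z .
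\]
Rescaling $\eps$ completes the proof.
\end{proof}

In particular, the integrality gap of $\mathrm{LP}_k$ is at most $9/5+\eps$ for a suitable constant $k=k(\eps)$.

\section{Rounding layered instances}\label{sec:round}

This section proves Theorem~\ref{thm:round}. Section~\ref{sec:par} collects all the numerical estimates. Sections~\ref{sec:first} and~\ref{sec:second} analyze the first and the second choices, and Section~\ref{sec:alg} gives the algorithm.

\subsection{Parameters}\label{sec:par}

Let $c=5/9$. For $0<y\leq1$, let
\[
 z(y)=1-c(1-y)=\frac{4+5y}{9},\qquad p(y)=\min\Big\{\frac56,\frac{c}{z(y)}\Big\},\qquad\theta(y)=-\ln(1-p(y)).
\]
If every interval $J$ is selected with probability $cx_J$, then a block $B$ stays uncovered with probability at least $z(y_B)$. An interval $I$ of $B$ will be a first choice with probability $p(y_B)x_I$. For $y\geq2/5$ we have $p(y)z(y)=c$, and the first choices suffice. For $y<2/5$ we have $p(y)=5/6$, and the second choices must supply the rest. Note that $\theta(y)\leq\ln6<9/5$.

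The analysis also uses the following functions, where $0\leq\sigma\leq1$:
\begin{gather*}
 v(y)=y\,p(y)^2\big(0.91+0.6\,p(y)\big),\qquad \zeta(y)=z(y)+\tfrac14\big((\tfrac25-y)^+\big)^2,\qquad\Phi_\sigma(y)=\zeta(y)-\frac{\sigma-y}{6},\\
 \rho(y)=\frac{c-\frac56z(y)}{1/y-9/5}=\frac{25y(2-5y)}{54(5-9y)}\quad\text{for }y\leq\tfrac25 .
\end{gather*}
Both $\zeta$ and $\Phi_\sigma$ are convex and differentiable, and $\zeta(1)=1$.

\begin{lem}\label{lem:num}
The following hold for $0<y\leq1$ and $0\leq\sigma\leq1$, with all functions evaluated at $y$.
\begin{enumerate}[(a)]
\item $y\theta\leq13/16$.
\item $y\int_0^\theta\!\int_0^\theta\exp\big(-h-h'+\frac{13}{16}\min\{h,h'\}\big)\,dh\,dh'\leq v$.
\item $\zeta'\leq p\zeta$, \ $\Phi_\sigma'\leq(2p-v)\Phi_\sigma$ \ and \ $(p-v)\zeta\geq1/6$.
\item If $y\leq2/5$, then $\frac{1+5\sigma}{6}(2z-\Phi_\sigma)-c\sigma\geq2\rho$.
\end{enumerate}
\end{lem}

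\begin{proof}
(a) For $y\leq2/5$, we have $y\theta=y\ln6$. On $[2/5,1]$, we have $y\theta=y\ln\frac{4+5y}{5y-1}$. The second derivative of this function has the sign of $8-15y$, so its first derivative is smallest at an endpoint. There it equals $\ln6-\frac53>0$ and $\ln\frac94-\frac{25}{36}>0$. Hence $y\theta$ is increasing, and it is at most $\ln\frac94<\frac{13}{16}$.

(b) Substituting $1-e^{-h}=ps$ and $1-e^{-h'}=ps'$ turns the left-hand side into $yp^2H(p)$, where
\[
 H(p)=\int_0^1\!\!\int_0^1\big(1-p\min\{s,s'\}\big)^{-13/16}ds\,ds'=\frac{32}{3p^2}\Big(p-\frac{16}{19}\big(1-(1-p)^{19/16}\big)\Big).
\]
The first expression shows that $H$ is convex. The second gives $H(5/9)<1.21$ and $H(5/6)<1.407$. Thus $H(p)\leq0.91+0.6p$ holds at both ends of $[5/9,5/6]$, and therefore on the whole range of $p$.

(c) We have $\Phi_\sigma\geq\Phi_1>0$ and $\Phi_\sigma'=\Phi_1'>0$, so the second inequality needs a proof only for $\sigma=1$.

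Let $y\geq2/5$. Then $\zeta'=c=p\zeta$ and $\Phi_1=(5+13y)/18$. With $y=1/p-4/5$, the second inequality becomes $(1-0.8p)(0.91+0.6p)(65-27p)\leq65-54p$, that is,
\[
 5.85-21.11p+27.744p^2-12.96p^3\geq0 .
\]
This cubic is decreasing, because its derivative has negative discriminant, and its value at $p=5/6$ is $0.025$. The third inequality follows from $p\zeta+\frac16=\Phi_1'\leq(2p-v)\Phi_1\leq(2p-v)\zeta$.

Now let $y=2/5-t$ with $0\leq t<2/5$. Then $p=5/6$ and $v=47y/48$. We get
\[
 \zeta'=\tfrac59-\tfrac t2\leq\tfrac59-\tfrac{25t}{54}=pz\leq p\zeta
 \qquad\text{and}\qquad
 (p-v)\zeta\geq\tfrac{53}{120}\cdot\tfrac49>\tfrac16 .
\]
Finally,
\[
 (2p-v)\Phi_1-\Phi_1'=\Big(\frac{51}{40}+\frac{47t}{48}\Big)\Big(\frac{17}{30}-\frac{13t}{18}+\frac{t^2}4\Big)-\frac{13}{18}+\frac t2\geq t\,(0.134-0.389t+0.244t^2).
\]
The last factor is decreasing on $[0,2/5]$ and positive at $2/5$.

(d) Using $(\frac25-y)^2\leq\frac25(\frac25-y)$, we get $2z-\Phi_\sigma\geq b+\sigma/6$, where $b=(91+110y)/225$. Minimizing a quadratic in $\sigma$ gives
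\[
 \frac{1+5\sigma}{6}\Big(b+\frac\sigma6\Big)-\frac{5\sigma}9\geq\frac b6-\frac{(19-30b)^2}{720}=\frac{311+58520y-48400y^2}{162000}.
\]
The right-hand side is at least $2\rho$ if and only if
\[
 1555-10199y-18680y^2+435600y^3\geq0 .
\]
For $y\leq0.12$, the first three terms already have a positive sum. For $y\geq0.12$, the cubic is increasing.
\end{proof}

\subsection{First choices}\label{sec:first}

Draw the proposals independently, and let $\mathcal R$ denote their collection. Each job $j$ then performs the following experiment with its own random bits.

A \emph{block of $j$} is a block to which some interval of $j$ belongs. For such a block $B$, let $\mu_B$ be the total $x$-value of these intervals. By (L2), $\sum_B\mu_B\leq1$. Choose disjoint segments $S_B\subseteq[0,1]$ of lengths $\mu_B$, in the order of the blocks.

By (L1), $R_B$ contains an interval of $j$ with probability $q=\mu_B/y_B$. If it does not, let $n_B=0$. If it does, let $n_B=i$ with probability $e^{-q}q^{i-1}/i!$ for $i\geq1$, and let $n_B=0$ with the remaining probability. This is possible since $1-e^{-q}\leq q$. The numbers $n_B$ are independent Poisson variables with means $\mu_B/y_B$. Place $n_B$ independent uniform \emph{points} in the rectangle $S_B\times[0,1/y_B]$. Together they form a Poisson process of intensity $1$ on the union of the rectangles. We call the two coordinates of a point its \emph{position} and its \emph{height}.

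A point of $B$ is a \emph{runner} if its height is at most $\theta(y_B)$, and a \emph{backup} if its height exceeds $9/5$. Note that $\theta(y_B)<1/y_B$ by Lemma~\ref{lem:num}(a). Add an independent Poisson process of intensity $1$, consisting of \emph{dummy} points, on the part of the strip $[0,1]\times[0,\infty)$ outside $\bigcup_B S_B\times[0,\theta(y_B)]$. If the lowest point among the runners and dummies is a runner of $B$, then the interval of $j$ in $R_B$ is the \emph{first choice} of $j$. If it is a dummy, then $j$ has no first choice.

The runners and dummies form a Poisson process of intensity $1$ on the strip, independent of the backups. The position of its lowest point is uniform, and the height is an independent exponential variable of mean $1$. Hence the first choice lies in $B$ with probability $p(y_B)\mu_B$. The points do not depend on which interval of $j$ is in $R_B$, so
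\begin{equation}\label{eq:first}
 \P(I\text{ is a first choice})=p(y_B)\,x_I\qquad\text{for every interval $I$ of $B$.}
\end{equation}
The experiments of distinct levels are independent. Those of distinct jobs are independent given $\mathcal R$.

\begin{lem}\label{lem:moment}
Let $Q$ be a set of intervals of a block $B$, at most one of which can be in $R_B$. Let $X$ be the probability, given $\mathcal R$, that $Q$ contains a first choice. Then $\E X=p(y_B)x(Q)$ and $\E X^2\leq v(y_B)x(Q)$.
\end{lem}

\begin{proof}
The mean is given by (\ref{eq:first}). Let $I\in Q$ belong to job $j$, and let $A$ range over the blocks of $j$ other than $B$. Write $h_A=\min\{h,\theta(y_A)\}$. A point of $A$ is a runner of height below $h$ with probability $y_Ah_A$. For $h\leq\theta(y_B)$, there is neither a dummy nor a point of $B$ below height $h$ with probability $\exp(-h+\sum_A\mu_Ah_A)$. Hence, given the numbers $n_A$, the first choice lies in $B$ with probability $(\mu_B/y_B)\,\kappa$, where
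\[
 \kappa=y_B\int_0^{\theta(y_B)}e^{-h}\prod_Ae^{\mu_Ah_A}(1-y_Ah_A)^{n_A}\,dh .
\]
Therefore, given the numbers $n_A$ and a value of $\mathcal R$ with $I\in R_B$, interval $I$ is the first choice with probability $\kappa$.

Since $n_A$ is Poisson with mean $\mu_A/y_A$,
\[
 \E\Big[e^{\mu_A(h_A+h'_A)}(1-y_Ah_A)^{n_A}(1-y_Ah'_A)^{n_A}\Big]=e^{\mu_Ay_Ah_Ah'_A}\leq e^{\frac{13}{16}\mu_A\min\{h,h'\}},
\]
where we used Lemma~\ref{lem:num}(a). The numbers $n_A$ are independent and $\sum_A\mu_A\leq1$, so Lemma~\ref{lem:num}(b) gives $\E\kappa^2\leq y_Bv(y_B)$.

Let $\kappa_I=\E[\kappa\mid\mathcal R]$. This variable depends only on the proposals of the blocks other than $B$, and $\E\kappa_I^2\leq y_Bv(y_B)$ by Jensen's inequality. We have $X=\kappa_I$ if $I\in Q\cap R_B$, and $X=0$ if $Q\cap R_B=\emptyset$. Thus $\E X^2=\sum_{I\in Q}(x_I/y_B)\,\E\kappa_I^2\leq v(y_B)x(Q)$.
\end{proof}

Call a block \emph{clear} if no first choice covers it. The next lemma limits the positive correlation between two blocks that few intervals cover together.

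\begin{lem}\label{lem:pair}
Let $B$ and $B'$ be blocks of the same level, possibly equal, and let $0\leq\sigma\leq1$. If the intervals covering both blocks have total $x$-value at most $1-\sigma$, then
\[
 \P(B\text{ and }B'\text{ are clear})\leq\tfrac12\big(\Phi_\sigma(y_B)+\Phi_\sigma(y_{B'})\big).
\]
\end{lem}

\begin{proof}
Let $\ell$ be the level of the two blocks. For $i\leq\ell$, let $y_i$ be the $y$-value of the ancestor of $B$ on level $i$, so that $y_0=1$ and $y_\ell=y_B$.

Fix $i<\ell$, and consider the intervals of level $i$ that cover both blocks, only $B$, and only $B'$. Let $X_0$, $X$ and $X'$ be the variables that Lemma~\ref{lem:moment} assigns to these three sets. Let $\gamma_i$ and $\alpha_i$ be the $x$-values of the first two sets. Then $y_{i+1}=y_i-\gamma_i-\alpha_i$.

Let $G_i$ be the event that no first choice of level $i$ covers $B$ or $B'$. We claim that
\[
 \P(G_i\mid\mathcal R)\leq(1-X_0)(1-X)(1-X').
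\]
If an interval of the first set is proposed, then $X=X'=0$ by (L1), and equality holds. Otherwise $X_0=0$, and each of the other two sets has at most one proposed interval. Given $\mathcal R$, two such intervals are first choices independently if their jobs differ, and never simultaneously if their jobs agree. This proves the claim.

Since $X_0X=0$, Lemma~\ref{lem:moment} gives
\[
 0\leq\E\big[(1-X_0)(1-X)^2\big]\leq1-p(y_i)\gamma_i-\big(2p(y_i)-v(y_i)\big)\alpha_i=:t_i .
\]
Define $t_i'$ in the same way for $B'$. The Cauchy--Schwarz inequality gives $\P(G_i)\leq\sqrt{t_it_i'}$. The levels are independent, so
\[
 \P(B\text{ and }B'\text{ are clear})\leq\prod_{i<\ell}\sqrt{t_it_i'}\leq\frac12\Big(\prod_{i<\ell}t_i+\prod_{i<\ell}t_i'\Big).
\]

By symmetry, it remains to show that $\prod_{i<\ell}t_i\leq\Phi_\sigma(y_\ell)$. Let $s$ be the last level on which $B$ and $B'$ have the same ancestor. The three estimates below use Lemma~\ref{lem:num}(c) and the convexity of $\zeta$ and $\Phi_\sigma$.

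For $i<s$, we have $\alpha_i=0$, hence
\[
 \zeta(y_i)\,t_i\leq\zeta(y_i)-\zeta'(y_i)\gamma_i\leq\zeta(y_{i+1}).
\]
Thus $\prod_{i<s}t_i\leq\zeta(y_s)$. If $B=B'$, then $s=\ell$ and $\sigma\leq y_\ell$, so $\zeta(y_\ell)\leq\Phi_\sigma(y_\ell)$ and we are done.

Otherwise $s<\ell$. The intervals covering both blocks have $x$-value $1-y_s+\gamma_s\leq1-\sigma$, so $\alpha_s\geq\sigma-y_{s+1}$. Therefore
\begin{align*}
 \zeta(y_s)\,t_s&=\zeta(y_s)\big(1-p(y_s)(\gamma_s+\alpha_s)\big)-\zeta(y_s)\big(p(y_s)-v(y_s)\big)\alpha_s\\
 &\leq\zeta(y_{s+1})-\alpha_s/6\ \leq\ \Phi_\sigma(y_{s+1}).
\end{align*}
For $i>s$, we have $\gamma_i=0$, hence
\[
 \Phi_\sigma(y_i)\,t_i\leq\Phi_\sigma(y_i)-\Phi_\sigma'(y_i)\alpha_i\leq\Phi_\sigma(y_{i+1}).
\]
All $t_i$ are non-negative, so these inequalities can be chained, and the lemma follows.
\end{proof}

\subsection{Second choices}\label{sec:second}

Fix a job $j$. Let $F$ be a random set of blocks of its level, independent of the experiment of $j$. In the algorithm, $F$ will consist of the blocks left uncovered by the earlier levels. For a block $B$ of $j$, let
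\begin{equation}\label{eq:r}
 f_B=\P(B\in F),\qquad r_B=\big(c-p(y_B)\max\{f_B,z(y_B)\}\big)^+ .
\end{equation}
We would like $j$ to make a second choice in $B$ with probability $\mu_Br_B$. Say that $B$ is \emph{available} if $B\in F$, job $j$ has a backup in $B$, and $j$ has no first choice in a block of $F$. The following lemma is Hall's condition for these demands.

\begin{lem}\label{lem:hall}
Suppose that all blocks $B,B'$ of $j$ satisfy
\[
 f_B\geq z(y_B)-\delta\qquad\text{and}\qquad\P(B,B'\in F)\leq\P(B\text{ and }B'\text{ are clear})+\delta .
\]
Then, for every set $T$ of blocks of $j$,
\[
 \P(\text{some block of $T$ is available})\geq\sum_{B\in T}\mu_Br_B-3\delta .
\]
\end{lem}

\begin{proof}
We may assume that $r_B>0$ for all $B\in T$, which implies $y_B<2/5$ and $p(y_B)=5/6$. Let $S=\bigcup_{B\in T}S_B$. For $s\in S_B$, write $B(s)=B$, $y(s)=y_B$ and $r(s)=r_B$. The positions of the backups in $S$ form a Poisson process of intensity $1/y(s)-9/5$. By the definition of $\rho$,
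\begin{equation}\label{eq:rho}
 r(s)\leq\rho(y(s))\,\big(1/y(s)-9/5\big)\qquad\text{for }s\in S.
\end{equation}

Condition on the backups, and suppose that at least one has its position in $S$. Let $a\leq b$ be the smallest and the largest such position. Let $D=S\cap[a,b]$, and let $\sigma$ be the Lebesgue measure of $D$. By (L2), the intervals covering both $B(a)$ and $B(b)$ have $x$-value at most $1-\sigma$. Let $G$ be the event that at least one of $B(a)$ and $B(b)$ is in $F$, and let $g$ be its probability. By inclusion--exclusion and Lemma~\ref{lem:pair},
\begin{equation}\label{eq:g}
 g\geq\tfrac12\big(2z-\Phi_\sigma\big)(y(a))+\tfrac12\big(2z-\Phi_\sigma\big)(y(b))-3\delta .
\end{equation}

The backups, the block of the first choice, and $F$ are independent. Hence the probability that $G$ occurs and $j$ has a first choice in a block of $F$ is the integral of $p(y(s))\,\P(G,\ B(s)\in F)$ over all segments of $j$. On $D$, the integrand is at most $\frac56f_{B(s)}\leq c-r(s)$. Elsewhere, it is at most $\frac56g$. So the conditional probability that some block of $T$ is available is at least
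\begin{align*}
 g-\tfrac56(1-\sigma)g-\int_D\big(c-r(s)\big)\,ds
 &=\frac{1+5\sigma}6\,g-c\sigma+\int_Dr(s)\,ds\\
 &\geq\rho(y(a))+\rho(y(b))+\int_Dr(s)\,ds-3\delta,
\end{align*}
by (\ref{eq:g}) and Lemma~\ref{lem:num}(d).

Now take the expectation over the backups, counting the first three terms as zero if $S$ holds no backup. The density of $a$ at $s\in S$ is $1/y(s)-9/5$ times the probability that $S$ holds no backup to the left of $s$. By (\ref{eq:rho}), the expectation of $\rho(y(a))$ is at least
\[
 \int_Sr(s)\,\P(\text{$S$ holds no backup to the left of $s$})\,ds .
\]
The same holds for $\rho(y(b))$, with right in place of left. The expectation of $\int_Dr$ is
\[
 \int_Sr(s)\,\P(\text{$S$ holds backups on both sides of $s$})\,ds .
\]
For each $s$, the three probabilities add up to at least $1$. Thus the three expectations add up to at least $\int_Sr=\sum_{B\in T}\mu_Br_B$.
\end{proof}

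\subsection{The rounding algorithm}\label{sec:alg}

The distribution of the uncovered blocks may have exponential support. To stay in polynomial time, Algorithm~\ref{alg:round} builds $N$ solutions side by side, called \emph{colors}, and works with their empirical distribution. Let $n$ be the number of intervals, and set
\[
 \eta=\frac{\delta}{2n},\qquad N=\Big\lceil\frac{n+\ln(10/\delta)}{\eta^2}\Big\rceil .
\]

\begin{algorithm}[ht]
\caption{\hspace{0.5cm}\textsc{TwoChoices}}\label{alg:round}
\begin{algorithmic}
\State For each color $i=1,\dots,N$, independently draw all proposals and points, and set $M_i:=\emptyset$.
\For{each level $\ell=1,2,\dots$}
  \State Let $F_i$ be the set of blocks of level $\ell$ that no interval of $M_i$ covers.
  \State Let $f_B$ be the fraction of colors with $B\in F_i$, and define $r_B$ by (\ref{eq:r}).
  \For{each job $j$ of level $\ell$}
    \State For each color $i$, add the first choice of $j$ to $M_i$ if its block is in $F_i$.
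    \State By a maximum flow, assign as many colors as possible to one block of $j$ each, so that
    \State \qquad color $i$ is assigned to a block that is available in color $i$ with respect to $F_i$, and
    \State \qquad block $B$ receives at most $\lfloor N\mu_Br_B\rfloor$ colors.
    \State If color $i$ is assigned to $B$, add to $M_i$ the interval of $j$ that $B$ proposes in color $i$.
  \EndFor
\EndFor
\State \textbf{output} $M_i$ and the proposals of color $i$, for a uniformly random $i$
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Algorithm~\ref{alg:round} runs in polynomial time. Each $M_i$ is admissible and consists of intervals proposed in color $i$. The output color is chosen independently of everything else, so its proposals have the required distribution.

Every block $B\in F_i$ is clear in color $i$. Indeed, suppose that a first choice $J$ covers $B$. Either $J$ was added to $M_i$, or an interval of $M_i$ covers the block of $J$, and hence covers $B$.

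We use Hoeffding's inequality: the average of $N$ independent $\{0,1\}$-variables differs from its mean by more than $\eta$ with probability at most $2e^{-2N\eta^2}$. We apply it to the following fractions of the colors.
\begin{enumerate}[1)]
\item For two blocks of the same level that have intervals, the fraction in which both are clear.
\item For an interval $I$ of a block $B$, the fraction in which $I$ is added as a first choice. We condition on the earlier levels, so the mean is $p(y_B)f_Bx_I$ by (\ref{eq:first}).
\item For a job and a non-empty set $T$ of its blocks, the fraction in which some block of $T$ is available. We again condition on the earlier levels. The mean is the probability in Lemma~\ref{lem:hall}, with $F=F_i$ for a uniformly random $i$.
\item For an interval $I$ of job $j$ and block $B$, the fraction in which $I$ is added as a second choice. We condition on the earlier levels and on the points and dummies of $j$, which determine the assignment. In the colors assigned to $B$, the proposed interval of $j$ is then $I$ with probability $x_I/\mu_B$, independently.
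\end{enumerate}
There are at most $n^2+2n+2^n\leq5\cdot2^n$ such fractions. By the choice of $N$, all of them are within $\eta$ of their means with probability at least $1-\delta$. Assume that this happens.

First we show that $f_B\geq z(y_B)-\delta$ for every block $B$. By 2) and 4), an interval $I$ of a block $A$ is selected in a fraction of at most
\[
 x_I\big(p(y_A)f_A+r_A\big)+2\eta\leq x_I\max\{p(y_A)f_A,c\}+2\eta
\]
of the colors. Let $B$ be a child of $A$, covered by $n'$ intervals of $A$. Their total $x$-value is $\alpha=y_A-y_B$, so
\[
 f_B\geq\min\big\{(1-\alpha p(y_A))f_A,\ f_A-c\alpha\big\}-2n'\eta .
\]
The minimum is a non-decreasing $1$-Lipschitz function of $f_A$. As $pz\leq c$, its value at $f_A=z(y_A)$ is $z(y_A)-c\alpha=z(y_B)$. On level $1$, we have $f_B=z(y_B)=1$. By induction, $z(y_B)-f_B$ is at most $2\eta$ times the number of intervals covering $B$, which is at most $\delta$.

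Together with 1) and the fact that the blocks of $F_i$ are clear, this verifies the hypotheses of Lemma~\ref{lem:hall}. By 3), for every set $T$ of blocks of a job, some block of $T$ is available in at least $N(\sum_{B\in T}\mu_Br_B-4\delta)$ colors. By the max-flow min-cut theorem, the assignment leaves at most $4\delta N$ units of the total capacity unused. Hence block $B$ receives at least $N(\mu_Br_B-5\delta)$ colors.

Using 2) and 4) again, an interval $I$ of $B$ is selected in a fraction of at least
\[
 x_I\big(p(y_B)f_B+r_B\big)-6\delta\geq cx_I-7\delta
\]
of the colors, because $f_B\geq\max\{f_B,z(y_B)\}-\delta$. Taking the failure probability into account, we get $\P(I\in M)\geq cx_I-8\delta$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} also holds for arcs of a circle. Fix a point, and try every possibility for the selected arc that contains it, including none. Deleting all arcs through the point and all arcs in conflict with the guessed one leaves an instance on the line.
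\end{remark}

\begin{remark}\label{rem:nested}
Suppose that $w_J\leq Cw_I$ whenever $I\subseteq J$, for a constant $C$. If $\Lambda\geq C$, then no block that has an interval is covered. We can then run the experiment of Section~\ref{sec:first} with $\theta=1$ and select all first choices, which takes each interval with probability $(1-1/e)x_I$. So the ratio $e/(e-1)+\eps$ of~\cite{COR,BNO} extends to these instances, however wide the overall range of the weights is.
\end{remark}

\section{Weighted throughput maximization}

This section extends Theorem~\ref{thm:main} to intervals that are given implicitly. There are $n$ jobs and any number of machines. On each machine, a job has a release time, a deadline, a positive length and a weight, all given in binary. A schedule runs a subset of the jobs without preemption, each on one machine between its release time and deadline. The jobs on a machine may not overlap, and the total weight is to be maximized.

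\begin{lem}\label{lem:starts}
For every fixed positive integer $m$, one can compute $n^{O(m^2)}$ starting times for each machine, such that some schedule using only these starting times has at least $1-1/m$ times the optimal weight.
\end{lem}

\begin{proof}
Consider one machine in an optimal schedule. Call the release times and deadlines on this machine \emph{anchors}, and the segments between consecutive anchors \emph{cells}. A scheduled job is \emph{crossing} if an anchor lies in the interior of its execution interval. Every other scheduled job lies in a cell, and may run anywhere in that cell. We modify the schedule in three steps.

First, consider each cell with more than $m$ non-crossing jobs. Among the $m$ longest of them, remove one of minimum weight, and let $q$ be its length. Pad each job of the cell that is not among the $m$ longest, rounding its length up to a multiple of $q/n$. A padded job has length at most $q$, and the total padding is at most $q$. The non-crossing jobs of a cell are consecutive in the schedule, so they can be repacked in the stretch they spanned before.

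Second, number the crossing jobs from left to right, and remove the lightest residue class modulo $m$. The first two steps lose at most a $1/m$ fraction of the weight.

Third, go through the jobs from left to right, and move each to the left until it starts at an anchor or at the end of its possibly padded predecessor. All release times and deadlines are still respected.

Split the schedule into \emph{runs}, beginning a new run at each job that starts at an anchor. The jobs of a run follow each other without idle time. If an anchor separated two consecutive jobs before the third step, then the later job begins a new run. So a run does not extend over a removed crossing job, and consecutive non-crossing jobs of a run come from the same cell. Thus a run has fewer than $m$ crossing jobs, and its other jobs come from at most $m$ cells.

It follows that every starting time is the sum of an anchor, at most $m^2+m$ job lengths, and at most $m$ numbers of the form $iq/n$, where $q$ is a job length and $i\in\{0,\dots,n^2\}$. There are $n^{O(m^2)}$ such sums.
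\end{proof}

\begin{thm}\label{thm:windows}
For every fixed $\eps>0$, weighted throughput maximization on unrelated machines has a randomized polynomial-time $(9/5+\eps)$-approximation algorithm.
\end{thm}

\begin{proof}
Apply Lemma~\ref{lem:starts} with a sufficiently large constant $m$. For each job and machine, list the execution intervals that begin at one of the computed times and respect the release time and the deadline. Place the machines on disjoint parts of the line, and apply Theorem~\ref{thm:main}.
\end{proof}

\section{Conclusion}

We obtained a $(9/5+\eps)$-approximation for job interval selection with arbitrary weights, and a polynomial-size relaxation whose integrality gap satisfies the same bound. The ratio carries over to circular arcs and to weighted throughput maximization on unrelated machines.

We have no reason to believe that $9/5$ is optimal, since the analysis of the second choices uses only two backups of a job. It remains open whether $e/(e-1)+\eps$ can be reached for all weights. By Remark~\ref{rem:nested}, the question concerns the instances in which some intervals contain much lighter ones. We also leave open whether the ratio $9/5+\eps$ can be attained deterministically, or with a running time whose exponent does not depend on $\eps$.

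\end{document}
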